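\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newenvironment{claim}{\par\medskip\noindent\underline{Claim:}\space}{\par\smallskip}
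\newenvironment{claimproof}{\par\noindent\underline{Proof of Claim:}\space}{\hfill $\blacksquare$\par\medskip}

\begin{document}

\title[Steady Ricci solitons with Euclidean volume growth]{A family of steady Ricci solitons with Euclidean volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension at least $35$ we construct complete steady gradient Ricci solitons that have Euclidean volume growth and are not Ricci-flat. The basic examples are diffeomorphic to the product of an affine Fermat hypersurface with a line. They are irreducible and non-collapsed at all scales, their scalar curvature is positive, and their curvature tends to zero at infinity. In contrast to the solitons of Bryant and Appleton they have no tip: the potential function has no critical point, and the tangent cone at infinity is the product of a Calabi-Yau cone with a line.
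\end{abstract}

\tableofcontents

\section{Introduction}
The aim of this paper is to construct non-collapsed steady Ricci solitons of a new kind, namely ones whose volume grows as fast as that of Euclidean space. A steady gradient Ricci soliton is a complete Riemannian manifold $(M^N,g)$ together with a potential function $f$ such that
\begin{equation}
\label{soliton}
\Ric + \nabla^2 f = 0.
\end{equation}
Pulling $g$ back by the flow of $\nabla f$ gives an eternal solution of the Ricci flow. Those steady solitons that satisfy the conclusion of Perelman's no local collapsing theorem \cite{Per02} are the natural candidates for models of Type II singularities, and so one would like to know what they can look like.

The familiar examples fall into two classes. On one side are the Ricci-flat manifolds with Euclidean volume growth. On the other are the solitons of Bryant \cite{Bry05}, Appleton \cite{App17}, Lai \cite{Lai24} and their relatives. These have a tip, at which $\nabla f$ vanishes, and open up along shrinking cylinders. Their volume growth is slower than Euclidean. It is natural to ask whether this division is a general fact, that is, whether a steady soliton with Euclidean volume growth must be Ricci-flat. We show that the answer is no.

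\begin{thm}
\label{main-thm}
For every $N \geq 35$ there exists a complete $N$-dimensional steady gradient Ricci soliton of bounded curvature which is not Ricci-flat and which, for some $\kappa>0$, satisfies
\begin{equation}
\label{euclid}
\mathrm{Vol}\, B(x,s) \geq \kappa s^N \quad \text{for all } x \in M \text{ and } s>0.
\end{equation}
\end{thm}

To our knowledge no such soliton was previously known in any dimension.

\subsection{Some background on non-collapsed steady solitons}
A manifold is called $\kappa$-non-collapsed if the inequality in (\ref{euclid}) holds for those balls on which $|\Rm| \leq s^{-2}$. Thus (\ref{euclid}) is the strongest form of non-collapsing. The $N$-dimensional solitons of Bryant and Appleton have volume growth of order $s^{(N+1)/2}$, and Bamler, Chan, Ma and Zhang \cite{BCMZ23} showed that this is the slowest rate possible for a steady soliton with bounded Nash entropy.

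In the other direction, two results support the division described above. Perelman proved that a non-flat ancient solution with bounded non-negative curvature operator never has Euclidean volume growth \cite[Proposition 11.4]{Per02}. In dimension four, a steady singularity model either is Ricci-flat and asymptotically locally Euclidean or has a cylindrical tangent flow at infinity \cite{BCDMZ22}. Recent classification results also concern solitons with a tip. These include the uniqueness of Appleton's solitons in their symmetry class \cite{DW26}, \cite{Law26}, and the classification of non-collapsed four-dimensional steady solitons with non-negative sectional curvature \cite{Den26}; see also \cite{Fan26}. Theorem \ref{main-thm} shows that in high dimensions, and without a sign condition on the curvature, a classification has to include solitons of a different shape.

\subsection{Steady solitons on Fermat hypersurfaces}
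For integers $2 \leq k \leq n$ let $F(z) = z_0^k + \dots + z_n^k$ on $\C^{n+1}$ and put
\begin{equation*}
X = \{F = 1\}, \qquad C = \{F = 0\}, \qquad \gamma = \frac{nk}{n+1-k}.
\end{equation*}
The manifold $X$ is homotopy equivalent to a wedge of $(k-1)^{n+1}$ spheres of dimension $n$ \cite{Mil68}. For the pairs $(n,k)$ considered below, $C$ carries a Calabi-Yau cone metric $g_C$, and $X$ carries a Calabi-Yau metric $\hat g$ that converges to $g_C$ at the rate $r^{-\gamma}$.

\begin{definition}
The pair $(n,k)$ is \emph{admissible} if
\begin{equation}
\label{admissible}
\frac{2n}{3} + 2 < \gamma < n-3.
\end{equation}
\end{definition}
The pair $(17,8)$, for which $\gamma = 13.6$, is admissible. In general (\ref{admissible}) says that $k$ lies between $\frac{(n+1)(2n+6)}{5n+6}$ and $\frac{(n+1)(n-3)}{2n-3}$. For $n>15$ this interval is longer than $\frac{n-15}{10}$, so every $n \geq 25$ belongs to an admissible pair.

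\begin{thm}[steady solitons without a tip]
\label{fermat-thm}
Let $(n,k)$ be admissible and $N = 2n+1$. For every sufficiently small $\delta>0$ there is a complete steady gradient Ricci soliton $(g,f)$ on $M = X \times \R$ with the following properties.
\begin{enumerate}
\item The inequality (\ref{euclid}) holds with $\kappa$ independent of $\delta$, and the tangent cone of $(M,g)$ at infinity is $C \times \R$.
\item The curvature tends to zero at infinity, the scalar curvature $R$ is positive, and $(M,g)$ is not a Riemannian product.
\item $R + |\nabla f|^2 = 1$ and $\sup R = O(\delta^{3/2})$. In particular $f$ has no critical point and is unbounded from above and from below.
\item As $\delta \rightarrow 0$ the metrics converge in $C^2_{loc}$ to $dt^2 + \hat g$. Infinitely many of them are pairwise non-homothetic.
\end{enumerate}
\end{thm}

Theorem \ref{main-thm} follows by taking $(n,k) = (17,8)$ and multiplying by a flat factor. The bound $35$ comes from our method, and we do not prove that these solitons occur as singularity models; see Section \ref{sec:conj}.

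\subsection{Idea of the construction}
The hypersurfaces $\{F = w\}$, $w \neq 0$, are scaled and rotated copies of $X$, of size $|w|^{1/\gamma}$. Far out, their metrics differ from $g_C$ by a Jacobi field that is linear in $w$ and of order $r^{-\gamma}$. On the cone one can let $w$ be a linear function of time and still solve the linearized Ricci flow, at the price of a term of order $r^{2-\gamma}$, which decays. Because $w$ is complex, we may take $w = i + \delta t$, which never vanishes. This suggests an eternal Ricci flow in which a copy of $X$ shrinks from infinite size to unit size and then grows again. If we regard $t$ as a space coordinate and set $f = t$, we obtain an approximate solution of (\ref{soliton}). The two inequalities (\ref{admissible}) make the energy of its error finite and small. We then remove the error by means of a Hardy inequality for the Lichnerowicz Laplacian of $X$.

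Several ingredients come from earlier work. Turning time into a space coordinate is the idea behind Ilmanen's elliptic regularization \cite{Ilm94} and the canonical solitons of Cabezas-Rivas and Topping \cite{CT12}. Calabi-Yau fibers with a slowly varying smoothing parameter were used to build Ricci-flat metrics on $\C^n$ in \cite{Li19}, \cite{CR21} and \cite{Sze19}. Ricci flows containing a slowly changing Ricci-flat bubble appear in \cite{BK17} and \cite{Sto19}, and strict positivity of the Lichnerowicz Laplacian is used for ALE spaces in \cite{DK21}. The metric $\hat g$ is an instance of the construction of Conlon and Hein \cite{CH13}, and Lemma \ref{low-degree} adapts an argument of Donnelly-Fefferman \cite{DF83} and Gromov \cite{Gro91}.

\section{Calabi-Yau metrics on Fermat hypersurfaces}
We fix an admissible pair for the rest of the paper. From (\ref{admissible}) we get $n>15$ and
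\begin{equation}
\label{numerics}
2k < n+1 < 3k, \qquad 2\gamma - 3 > n, \qquad 2\gamma - n > n - \gamma > 3.
\end{equation}
Let $G$ be the group of diagonal matrices $\zeta = (\zeta_0, \dots, \zeta_n)$ with $\zeta_j^k = 1$, and let $\chi(\zeta) = \zeta_0 \cdots \zeta_n$. The equation $dF \wedge \Omega = dz_0 \wedge \dots \wedge dz_n$ defines a holomorphic volume form on the smooth part of each level set of $F$. It satisfies $\zeta^* \Omega = \chi(\zeta) \Omega$.

The Fermat hypersurface $\{F=0\} \subset \C P^n$ has a K\"ahler-Einstein metric of positive scalar curvature \cite{Tia00}, \cite{AGP06}. This metric is unique, because the automorphism group is finite, and hence $G$-invariant. The Calabi ansatz then gives a $G$-invariant Ricci-flat cone metric $g_C$ on $C$. Its K\"ahler form is $\frac{i}{2}\partial\bar\partial r^2$, its volume form is a constant multiple of $\Omega \wedge \bar\Omega$, and its radius function satisfies $r(\lambda z) = |\lambda|^{k/\gamma} r(z)$. The Reeb field $\xi = J(r\partial_r)$ is a Killing field, with flow $z \mapsto e^{is\gamma/k} z$.

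We write $T = O(r^p)$ if $|\nabla^j T| \leq C_j r^{p-j}$ for all $j \geq 0$. A tensor $T$ on the cone is \emph{homogeneous of order $p$} if $r^{-p} T$ is parallel along rays. We say that $T$ has an \emph{expansion of order $p$} with leading term $T_0$ if
\begin{equation*}
T = T_0 + T_1 + O(r^{p-2\gamma}), \qquad \Lie_\xi T_0 = 0, \qquad \Lie_\xi^2 T_1 = -\gamma^2 T_1,
\end{equation*}
where $T_0$ and $T_1$ are homogeneous of orders $p$ and $p - \gamma$. The class of tensors with an expansion is closed under products, contractions and differentiation, and it contains the inverse of any metric in it. In Appendix A we deduce the following from \cite{CH13}.

\begin{thm}
\label{CY}
There is a $G$-invariant function $u$ on $X$ such that $i \partial \bar\partial u$ is the K\"ahler form of a complete Ricci-flat metric $\hat g$ for which $\Omega$ is parallel. Under a $G$-equivariant identification of the ends of $X$ and $C$, the tensors $J$, $\hat g$ and $u$ have expansions of orders $0$, $0$ and $2$, with leading terms $J_C$, $g_C$ and $r^2/2$.
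\end{thm}

Let $Z = \nabla u$. Then $|Z|^2 - 2u = O(r^{2-\gamma})$ is bounded, so we can choose a constant $c_0$ such that $\rho = (2u + c_0)^{1/2}$ satisfies
\begin{equation*}
\rho \geq 1, \qquad |Z| \leq \rho, \qquad |\nabla \rho| \leq 1.
\end{equation*}
We use $\rho$ in place of $r$ on $X$. Let $\cS$ be the space of smooth tensors on $X$ with $\rho^{j+1} \nabla^j T \in L^2$ for all $j \geq 0$. By (\ref{numerics}) and the Sobolev embedding on rescaled annuli,
\begin{equation}
\label{S-inclusion}
T = O(\rho^{2-2\gamma}) \;\Longrightarrow\; T \in \cS \;\Longrightarrow\; T = O(\rho^{-n-1}).
\end{equation}
The operators $\Lie_Z$ and $\Lie_{JZ}$ preserve $\cS$ and each of the classes $O(\rho^p)$.

On a Ricci-flat manifold the Lichnerowicz Laplacian is $\Delta_L h = \Delta h + 2 \Rm(h)$, where the sign is fixed by $\Rm(g) = \Ric$. A symmetric $2$-tensor is \emph{anti-Hermitian} if $h(J\cdot, J\cdot) = -h$. Such a tensor is trace-free. Changing the modulus and the argument of $w$ corresponds to the two tensors
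\begin{equation*}
A = \Lie_Z \hat g - 2 \hat g, \qquad B = \Lie_{JZ} \hat g,
\end{equation*}
which we combine into the complex tensor $H = -A - iB$.

\begin{lem}
\label{H-lemma}
The tensors $A$ and $B$ are $G$-invariant, anti-Hermitian and divergence-free, they lie in the kernel of $\Delta_L$, and they do not vanish identically. Moreover $H = O(\rho^{-\gamma})$ and
\begin{equation}
\label{H-homog}
(\Lie_Z - 2 + \gamma) H = O(\rho^{-2\gamma}), \qquad (\Lie_{JZ} - i \gamma) H = O(\rho^{-2\gamma}).
\end{equation}
\end{lem}
\begin{proof}
The Hermitian part of $\nabla^2 u$ is $\hat g$. Hence $A = 2(\nabla^2 u - \hat g)$ is anti-Hermitian, $B = -A(J\cdot, \cdot)$ and $\Delta u = 2n$. As $\hat g$ is Ricci-flat, $\Delta Z = \nabla \Delta u = 0$. It follows that $\dv A = 0$ and $\Delta_L A = \Lie_{\Delta Z} \hat g = 0$, and the same holds for $B$. If $A$ or $B$ vanished identically, then $u$ would be proper and strictly convex and $X$ would be contractible, which it is not.

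Denote by $g_1$, $Z_1$ and $Z_2$ the second terms in the expansions of $\hat g$, $Z$ and $JZ$, whose leading terms are $g_C$, $r \partial_r$ and $\xi$. Up to errors $O(r^{-2\gamma})$ the tensors $A$ and $B$ equal
\begin{equation*}
A_1 = -\gamma g_1 + \Lie_{Z_1} g_C, \qquad B_1 = \Lie_\xi g_1 + \Lie_{Z_2} g_C.
\end{equation*}
These are homogeneous of order $-\gamma$, which gives $H = O(\rho^{-\gamma})$ and the first part of (\ref{H-homog}). They are also trace-free and divergence-free on the cone. Therefore so is
\begin{equation*}
\Lie_\xi A_1 + \gamma B_1 = \Lie_Y g_C, \qquad Y = \Lie_\xi Z_1 + \gamma Z_2,
\end{equation*}
and this implies $\Delta Y = 0$. If a non-zero harmonic vector field on the cone is homogeneous of order $p$, then $p(p+2n-2)$ is an eigenvalue of a connection Laplacian $\nabla^* \nabla$ on the link. For $p = 1 - \gamma$ this number is negative, so $Y = 0$. Thus $\Lie_\xi A_1 = -\gamma B_1$. Applying $\Lie_\xi$ once more gives $\Lie_\xi B_1 = \gamma A_1$, and the second part of (\ref{H-homog}) follows.
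\end{proof}

\section{Strict stability of $\hat g$}
In this section we prove a Hardy inequality for $\Delta_L$ and use it to solve $\Delta_L K = H$. Norms without a subscript are $L^2$-norms. Set
\begin{equation*}
\norm{T}_{\cH}^2 = \norm{\nabla T}^2 + \norm{T/\rho}^2,
\end{equation*}
and let $\cH$ be the completion of the compactly supported tensors of a given type in this norm. For a differential form $\alpha$ put $\cD(\alpha) = \norm{d\alpha}^2 + \norm{d^*\alpha}^2$. Since $\Rm = O(\rho^{-2})$, the Weitzenb\"ock formula gives
\begin{equation}
\label{weitzenbock}
\norm{\nabla \alpha}^2 \leq \cD(\alpha) + C \norm{\alpha/\rho}^2.
\end{equation}

\begin{lem}
\label{low-degree}
There is a $c>0$ such that $\cD(\alpha) \geq c \norm{\alpha}_\cH^2$ for all forms $\alpha \in \cH$ of degree $p \leq 2$.
\end{lem}
\begin{proof}
The Hodge Laplacian preserves types, so we may assume that $\alpha$ is compactly supported and of pure type. The difference $\Lie_Z \alpha - \nabla_Z \alpha - p \alpha$ is given by the action of the anti-Hermitian tensor $A/2$ on $\alpha$. This action changes the type, so the difference is orthogonal to $\alpha$. Using $\dv Z = 2n$ we find
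\begin{equation*}
\re \int \rho^{-2} \langle \Lie_Z \alpha, \alpha \rangle = \int \Big( p - n + \frac{|Z|^2}{\rho^2} \Big) \frac{|\alpha|^2}{\rho^2} \leq -(n-p-1) \norm{\alpha/\rho}^2.
\end{equation*}
By Cartan's formula $\Lie_Z = d \iota_Z + \iota_Z d$ and an integration by parts, the absolute value of the left hand side is at most $(\norm{d\alpha} + \norm{d^*\alpha}) \norm{\alpha/\rho} + 2\norm{\alpha/\rho}^2$. Hence $(n-p-3) \norm{\alpha/\rho} \leq \norm{d\alpha} + \norm{d^*\alpha}$, and we conclude by (\ref{weitzenbock}).
\end{proof}

This argument gives nothing in the middle degree, where we will use the symmetry instead. Call $\alpha$ a \emph{$\chi$-form} if it is a primitive $(n-1,1)$-form on $X$ with $\zeta^* \alpha = \chi(\zeta) \alpha$ for all $\zeta \in G$.

\begin{lem}
\label{end-hardy}
There are $\Lambda>2$ and $\rho_0$ such that $\cD(\alpha) \geq \Lambda^2 \norm{\alpha/\rho}^2$ for every $\chi$-form $\alpha \in \cH$ supported in $\{\rho \geq \rho_0\}$.
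\end{lem}
\begin{proof}
First let $\alpha$ be any compactly supported form on $C \setminus \{0\}$ with character $\chi$. The flow of $\xi$ at time $2\pi/\gamma$ is multiplication by $e^{2\pi i/k}$. On this element of $G$ the character $\chi$ takes the value $e^{2\pi i (n+1)/k} = e^{2\pi i n/\gamma}$. Thus $\alpha$ is a sum of Fourier modes with $\Lie_\xi \alpha = i q \alpha$ and $q \in n + \gamma \Z$. By (\ref{numerics}) we have $|q| \geq n - \gamma$. For a single mode, Cartan's formula gives
\begin{equation*}
i q \norm{\alpha/r}^2 = \int r^{-2} \big( \langle \iota_\xi \alpha, d^* \alpha \rangle + \langle d\alpha, \xi^\flat \wedge \alpha \rangle \big) + 2 r^{-3} \langle \iota_\xi \alpha, \iota_{\partial_r} \alpha \rangle.
\end{equation*}
Now $|\iota_\xi \alpha|^2 + |\xi^\flat \wedge \alpha|^2 = r^2 |\alpha|^2$. Since $\xi/r$ and $\partial_r$ are orthonormal, we also have $2 |\langle \iota_\xi \alpha, \iota_{\partial_r} \alpha \rangle| \leq r |\alpha|^2$. Therefore $(|q| - 1) \norm{\alpha/r} \leq \cD(\alpha)^{1/2}$. Different modes are orthogonal, so
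\begin{equation*}
\cD(\alpha) \geq (n - \gamma - 1)^2 \norm{\alpha/r}^2
\end{equation*}
on the cone, and $n - \gamma - 1 > 2$. For forms supported in $\{\rho \geq \rho_0\}$, replacing $g_C$ by $\hat g$ changes $\cD(\alpha)$ by at most $C \rho_0^{-\gamma} \norm{\alpha}_\cH^2$. As $\rho/r \rightarrow 1$, the lemma follows from (\ref{weitzenbock}) when $\rho_0$ is large.
\end{proof}

We fix a $G$-invariant cut-off function $\theta$ with $\theta = 0$ on $\{\rho \leq \rho_0\}$ and $\theta = 1$ on $\{\rho \geq 2 \rho_0\}$.

\begin{lem}
\label{decay}
If a $\chi$-form $\alpha \in \cH$ satisfies $(dd^* + d^*d) \alpha = P$ with $P = O(\rho^{-2\gamma})$, then $\alpha \in \cS$.
\end{lem}
\begin{proof}
By (\ref{numerics}) we have $\rho^{j+3} \nabla^j P \in L^2$ for all $j$. For large $L$ let $\psi = \theta \min(\rho, L)^2$. Testing the equation with $\psi^2 \alpha$ yields
\begin{equation*}
\cD(\psi \alpha) = \re \int \psi^2 \langle P, \alpha \rangle + \int |\nabla \psi|^2 |\alpha|^2.
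\end{equation*}
On $\{\rho \geq 2\rho_0\}$ we have $|\nabla \psi| \leq 2 \psi / \rho$. So Lemma \ref{end-hardy} implies
\begin{equation*}
(\Lambda^2 - 4) \norm{\psi \alpha/\rho}^2 \leq \norm{\rho^3 P} \norm{\psi \alpha/\rho} + C,
\end{equation*}
with $C$ independent of $L$. Letting $L \rightarrow \infty$ shows that $\rho \alpha \in L^2$. Interior elliptic estimates on rescaled annuli give the bounds on the derivatives.
\end{proof}

\begin{lem}
\label{middle-degree}
There is a $c>0$ such that $\cD(\alpha) \geq c \norm{\alpha}_\cH^2$ for all $\chi$-forms $\alpha \in \cH$.
\end{lem}
\begin{proof}
We first exclude a kernel.
\begin{claim}
A $\chi$-form $\alpha \in \cH$ with $\cD(\alpha) = 0$ vanishes.
\end{claim}
\begin{claimproof}
The form $\alpha$ is closed, and $\alpha = O(\rho^{-n-1})$ by Lemma \ref{decay} and (\ref{S-inclusion}). Integrating $\iota_{\partial_r} \alpha$ along rays from infinity, we obtain a form $\eta = O(\rho^{-n})$ on the end, with character $\chi$, such that $d\eta = \alpha$. Then $\alpha_c = \alpha - d(\theta \eta)$ is closed and compactly supported, and Stokes' theorem gives
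\begin{equation}
\label{same-square}
\int_X \alpha_c \wedge \bar\alpha_c = \int_X \alpha \wedge \bar\alpha.
\end{equation}
Extend $\alpha_c$ by zero to the smooth projective hypersurface $\bar X = \{F = z_{n+1}^k\} \subset \C P^{n+1}$. It defines a class in the $\chi$-eigenspace of $H^n(\bar X, \C)$. Since $\chi \neq 1$, this eigenspace consists of primitive classes.

By Griffiths' theorem \cite{Gri69}, taking residues identifies the part of degree $(q+1)k - n - 2$ of the ring $\C[z_0, \dots, z_{n+1}]/(z_0^{k-1}, \dots, z_{n+1}^{k-1})$ with $H^{n-q,q}_{prim}(\bar X)$. The residue map multiplies characters by $\chi$. The only $G$-invariant monomials in this ring are $z_{n+1}^j$ with $0 \leq j \leq k-2$. So the $\chi$-eigenspace meets $H^{n-q,q}_{prim}$ only when $qk < n+1 < (q+1)k$, and by (\ref{numerics}) this means $q = 2$.

Hence $[\alpha_c]$ is primitive of type $(n-2,2)$. Put $\varsigma = (-1)^{n(n-1)/2} i^{n-2}$. The Hodge-Riemann relations on $\bar X$ give $\varsigma \int \alpha_c \wedge \bar\alpha_c \leq 0$. On the other hand $\alpha$ is pointwise primitive of type $(n-1,1)$, so $\varsigma\, \alpha \wedge \bar\alpha$ is a positive multiple of $|\alpha|^2 \,d\mathrm{vol}$. By (\ref{same-square}) we get $\alpha = 0$.
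\end{claimproof}

If the lemma were false, there would be $\chi$-forms with $\norm{\alpha_j}_\cH = 1$ and $\cD(\alpha_j) \rightarrow 0$. By the claim their only weak limit is zero, so $\alpha_j \rightarrow 0$ in $L^2_{loc}$. Then $\cD(\theta \alpha_j) \rightarrow 0$, and Lemma \ref{end-hardy} gives $\norm{\alpha_j/\rho} \rightarrow 0$. This contradicts (\ref{weitzenbock}).
\end{proof}

A real symmetric $2$-tensor on $X$ is the sum of a Hermitian and an anti-Hermitian part. The Hermitian part corresponds, through $J$, to a $(1,1)$-form. The anti-Hermitian part corresponds to a primitive $(n-1,1)$-form: take its $(0,2)$-component, raise one index and contract with $\Omega$. Both correspondences are parallel and, up to constants, isometric. They carry $-\Delta_L$ to the Hodge Laplacian, because both operators are the standard Laplacian of the holonomy bundle; see \cite{SW19}. Under the second correspondence $G$-invariant tensors become $\chi$-forms. So Lemmas \ref{low-degree} and \ref{middle-degree} give:

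\begin{cor}
\label{stability}
There is a $c>0$ such that every $G$-invariant symmetric $2$-tensor $h \in \cH$ satisfies
\begin{equation*}
\int_X |\nabla h|^2 - 2 \langle \Rm(h), h \rangle \geq c \norm{h}_\cH^2.
\end{equation*}
\end{cor}

\begin{lem}
\label{K-lemma}
There is a $G$-invariant, anti-Hermitian, divergence-free complex tensor $K = O(\rho^{2-\gamma})$ with $\Delta_L K = H$ and
\begin{equation}
\label{K-homog}
(\Lie_Z - 4 + \gamma) K \in \cS, \qquad (\Lie_{JZ} - i \gamma) K \in \cS.
\end{equation}
\end{lem}
\begin{proof}
By (\ref{H-homog}) and $\nabla^2 u = \hat g + O(\rho^{-\gamma})$ we have $\nabla_Z H = -\gamma H + O(\rho^{-2\gamma})$. Hence
\begin{equation*}
\Delta_L (uH) = 2nH + 2 \nabla_Z H = (2n - 2\gamma) H + O(\rho^{-2\gamma}).
\end{equation*}
Let $K_0 = uH/(2n - 2\gamma)$. The tensor $H - \Delta_L K_0$ is $G$-invariant, anti-Hermitian and $O(\rho^{-2\gamma})$. Apply Lemma \ref{middle-degree} and the Lax-Milgram theorem to its real and imaginary parts. This gives a $G$-invariant anti-Hermitian $K_1 \in \cH$ with $\Delta_L K_1 = H - \Delta_L K_0$, and $K_1 \in \cS$ by Lemma \ref{decay}.

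Put $K = K_0 + K_1$. Since $Zu - 2u = O(\rho^{2-\gamma})$ and $(JZ) u = 0$, it follows from (\ref{H-homog}) that both operators in (\ref{K-homog}) send $K_0$ to $O(\rho^{2-2\gamma})$. With (\ref{S-inclusion}) this proves (\ref{K-homog}) and $K = O(\rho^{2-\gamma})$. Finally, $\Delta (\dv K) = \dv H = 0$ and $\dv K \rightarrow 0$ at infinity, so $\dv K = 0$ by the maximum principle.
\end{proof}

\section{Approximate solitons}
From now on $\delta>0$ is small, and all constants are independent of $\delta$ and $t$. Define
\begin{equation*}
w = i + \delta t, \qquad \eps = |w|^{1/\gamma} \geq 1, \qquad \sigma = a + ib = \frac{\delta}{\gamma w}, \qquad m = \delta \eps^{-\gamma},
\end{equation*}
where $a$ and $b$ are real. Writing a dot for $\partial_t$, we have
\begin{equation}
\label{sigma-ode}
\dot\eps = a \eps, \qquad \dot\sigma = -\gamma \sigma^2, \qquad |\sigma| \leq m, \qquad \eps^2 m \leq \delta.
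\end{equation}
The time-dependent vector field $Y_t = -aZ + bJZ$ grows at most linearly. So it generates diffeomorphisms $\phi_t$ of $X$, with $\phi_0 = \mathrm{id}$, which commute with $G$. Set
\begin{equation*}
g_t = \eps^2 \phi_t^* \hat g, \qquad \beta_t = \eps^4 \phi_t^* \re (\sigma K), \qquad q_t = g_t + \beta_t.
\end{equation*}
Our approximate soliton on $M = X \times \R$ is the metric
\begin{equation*}
\tilde g = dt^2 + q_t
\end{equation*}
with potential function $t$. We write $V = \nabla t = \partial_t$. The natural length scale on $M$ is the proper function $\varrho(x,t) = \eps(t) \rho(\phi_t(x)) \geq 1$.

By the definition of $H$,
\begin{equation}
\label{gdot}
\dot g_t = \eps^2 \phi_t^* (-aA + bB) = \eps^2 \phi_t^* \re (\sigma H).
\end{equation}
Thus $\dot g_t$ and $\beta_t$ are trace-free and divergence-free for $g_t$, and
\begin{equation}
\label{balance}
\Delta_L^{g_t} \beta_t = \dot g_t.
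\end{equation}
For a fixed tensor $T$ and $p \in \R$, the equations (\ref{sigma-ode}) give
\begin{equation}
\label{key-derivative}
\partial_t \big( \eps^p \phi_t^* (\sigma T) \big) = \eps^p \sigma \, \phi_t^* \big( -a (\Lie_Z - p + \gamma) T + b (\Lie_{JZ} - i\gamma) T \big).
\end{equation}
This is where it matters that $w$ is linear in $t$: the operators on the right are exactly those in (\ref{H-homog}) and (\ref{K-homog}).

We use the following notation. For a family $T_t$ of covariant $j$-tensors on $X$ let $\underline{T} = \eps^{-j} (\phi_t^{-1})^* T_t$, so that $|T_t|_{g_t} = |\underline T|_{\hat g} \circ \phi_t$. Let $\lambda$ be a product of powers of $\delta$ and $\eps$. We write $T = O(\lambda \rho^p)$, respectively $T \in \lambda \cS$, if for every $l \geq 0$ the tensors $(\lambda m^l)^{-1} \underline{\partial_t^l T}$ are uniformly $O(\rho^p)$, respectively uniformly bounded in $\cS$. A covariant derivative of $g_t$ contributes a factor $\eps^{-1}$, and
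\begin{equation*}
\underline{\partial_t T} = (\partial_t + ja + \Lie_{Y_t}) \underline T.
\end{equation*}
By (\ref{sigma-ode}), each $t$-derivative of a monomial in $\eps$, $a$ and $b$ gains a factor $m$. So (\ref{gdot}), (\ref{key-derivative}) and Lemmas \ref{H-lemma} and \ref{K-lemma} show that
\begin{equation}
\label{sizes}
\dot g_t = O(m \rho^{-\gamma}), \qquad \beta_t = O(\eps^2 m \rho^{2-\gamma}), \qquad \ddot g_t \in m^2 \cS, \qquad \dot\beta_t \in \eps^2 m^2 \cS.
\end{equation}
In particular $\dot q_t = O(m \rho^{-\gamma})$. In terms of $\varrho$ this means
\begin{equation}
\label{sizes-varrho}
|\beta_t| + \varrho |\nabla \beta_t| + \varrho^2 |\nabla^2 \beta_t| \leq C \delta \varrho^{2-\gamma}, \qquad |\dot q_t| \leq C \delta \varrho^{-\gamma}.
\end{equation}
Hence $\tilde g$ is a metric, and it is uniformly equivalent to $dt^2 + g_t$. It is complete, because on bounded $t$-intervals the metrics $g_t$ are uniformly equivalent to $\hat g$.

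The slices of $M$ have second fundamental form $\frac12 \dot q_t = \nabla^2 t$. So the Gauss, Codazzi and Riccati equations, together with (\ref{sizes}), give for all $j \geq 0$
\begin{equation}
\label{curvature}
|\Rm(\tilde g) - \Rm(g_t)| \leq C \delta \varrho^{-2}, \quad |\nabla^j \Rm(\tilde g)| \leq C_j \varrho^{-2}, \quad |\nabla^{j+1} V| \leq C_j \delta \varrho^{-2}.
\end{equation}
Here $\Rm(g_t)$ is extended by zero in the $t$-direction. We also note that $\dot\varrho = \eps a (\rho^2 - |Z|^2)/\rho$, evaluated at $\phi_t(x)$, so that
\begin{equation}
\label{lipschitz}
|\nabla \varrho|_{g_t} \leq 1, \qquad |\dot \varrho| \leq C \delta \varrho^{-1}.
\end{equation}
Until the end of Section \ref{sec:potential}, derivatives and norms on $M$ refer to $\tilde g$ unless we indicate otherwise.

\begin{lem}
\label{error}
The error $E = \Ric(\tilde g) + \nabla^2 t$ satisfies $|E| \leq C \delta^2$ and $\norm{\varrho \nabla^j E} \leq C_j \delta^{3/2}$ for all $j \geq 0$.
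\end{lem}
\begin{proof}
For a metric of the form $dt^2 + q_t$ the components of $E$ are
\begin{align*}
E(V,V) &= -\tfrac12 \tr_q \ddot q + \tfrac14 |\dot q|_q^2, \\
E(V, \cdot)|_{TX} &= \tfrac12 (\dv_q \dot q - d \tr_q \dot q), \\
E|_{TX} &= \big( \Ric(q_t) + \tfrac12 \dot g_t \big) + \tfrac12 \dot\beta_t - \tfrac12 \ddot q + \dot q * \dot q.
\end{align*}
We check that each term lies in $\eps^2 m^2 \cS$. For $\dot\beta_t$, $\ddot q$ and $\dot q * \dot q$ this follows from (\ref{sizes}) and (\ref{S-inclusion}).

The metric $g_t$ is Ricci-flat, and $\beta_t$ is trace-free and divergence-free. So the part of $\Ric(q_t)$ that is linear in $\beta_t$ equals $-\frac12 \Delta_L \beta_t$, which cancels $\frac12 \dot g_t$ by (\ref{balance}). What remains is quadratic in $\beta_t$ and is $O(\eps^2 m^2 \rho^{2-2\gamma})$.

In the mixed component, $\dot g_t$ is trace-free and divergence-free for $g_t$. So only terms of the form $\beta * \nabla \dot q$, $\nabla \beta * \dot q$ and $\nabla \dot\beta$ are left, and these lie in $\eps m^2 \cS$.

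Thus all components of $E$ lie in $\eps^2 m^2 \cS$, and in particular $|E| \leq C \delta^2$. Covariant derivatives for $\tilde g$ differ from derivatives along the slices and in $t$ by terms involving $\dot q_t$ and $\nabla \beta_t$, which are bounded together with all their derivatives. Substituting $\tau = \delta t$, we obtain
\begin{equation*}
\int_M \varrho^2 |\nabla^j E|^2 \leq C_j \int_\R \eps^{2n+2} (\eps^2 m^2)^2 \, dt = C_j \delta^3 \int_\R |i + \tau|^{\frac{2n+6}{\gamma} - 4} \, d\tau.
\end{equation*}
The last integral is finite precisely because $\gamma > \frac{2n}{3} + 2$.
\end{proof}

\begin{lem}
\label{sobolev}
Every compactly supported function $v$ on $M$ satisfies
\begin{equation}
\label{sobolev-ineq}
\norm{v}_{L^{N/(N-1)}} \leq C \norm{\nabla v}_{L^1}, \qquad \norm{v}_{L^{2N/(N-2)}} \leq C \norm{\nabla v}.
\end{equation}
\end{lem}
\begin{proof}
We may work with $dt^2 + g_t$ and assume $v \geq 0$. The manifold $(X, \hat g)$ is Ricci-flat and has Euclidean volume growth, so it satisfies the Euclidean $L^1$-Sobolev inequality; see for instance \cite{Bre23}. By scale invariance each $g_t$ satisfies it with the same constant. Since $\dot g_t$ is trace-free, the volume form of $g_t$ does not depend on $t$. Therefore $\int_{X} v(\cdot, t) \leq \int_M |\partial_t v|$ for all $t$. By H\"older's inequality, on each slice
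\begin{equation*}
\int_X v^{1 + \frac{1}{2n}} \leq \Big( \int_X v^{\frac{2n}{2n-1}} \Big)^{\frac{2n-1}{2n}} \Big( \int_X v \Big)^{\frac{1}{2n}} \leq C \int_X |\nabla v| \; \Big( \int_M |\partial_t v| \Big)^{\frac{1}{2n}}.
\end{equation*}
Integrating in $t$ proves the first inequality. The second follows by applying the first to a power of $v$.
\end{proof}

The first inequality is equivalent to the isoperimetric inequality. It therefore implies the volume bound (\ref{euclid}) for every metric that is uniformly equivalent to $\tilde g$. Together with (\ref{curvature}) this shows that $\tilde g$ has bounded geometry, uniformly in $\delta$.

We define $\norm{\cdot}_\cH$ and $\cD$ on $M$ as on $X$, with $\varrho$ in place of $\rho$. By (\ref{lipschitz}), cutting off with functions of $\varrho$ shows that compactly supported tensors are dense among those with $\norm{T}_\cH < \infty$.

\begin{lem}
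\label{coercive}
There is a $c>0$ such that for small $\delta$
\begin{equation*}
\int_M |\nabla h|^2 - 2 \langle \Rm(h), h \rangle \geq c \norm{h}_\cH^2, \qquad \cD(\alpha) \geq c \norm{\alpha}_\cH^2
\end{equation*}
for all $G$-invariant symmetric $2$-tensors $h \in \cH$ and all $2$-forms $\alpha \in \cH$ on $M$.
\end{lem}
\begin{proof}
Along a slice, $h$ splits into a function, a $1$-form and a symmetric $2$-tensor on $X$. Apply Lemma \ref{low-degree} to the first two and Corollary \ref{stability} to the third. These estimates are scale invariant, so they hold for $g_t$ with the weight $\varrho$.

By (\ref{sizes-varrho}) and (\ref{curvature}), passing from $g_t$ to $\tilde g$ changes the metric by $O(\delta)$, the connection along the slice by $O(\delta \varrho^{-1})$, and the curvature by $O(\delta \varrho^{-2})$. For small $\delta$ the resulting errors can be absorbed. Adding $|\nabla_V h|^2$ and integrating in $t$ gives the first inequality.

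For the second, write $\cD(\alpha)$ by means of the Weitzenb\"ock formula, split $\alpha$ into a $1$-form and a $2$-form on $X$, and argue in the same way with Lemma \ref{low-degree}.
\end{proof}

\section{Existence of complete solitons}
In this section we correct $\tilde g$ to an exact soliton, which at first need not be gradient. For $g = \tilde g + h$ let $W^l = g^{ij} (\Gamma^l_{ij} - \tilde\Gamma^l_{ij})$ be the DeTurck vector field. The standard formula for the Ricci-DeTurck operator \cite[Lemma 2.1]{Shi89} gives
\begin{equation}
\label{deturck}
-2 \Ric(g) - \Lie_{V - W}\, g = -2E + Lh + Q(h),
\end{equation}
where
\begin{align*}
Lh &= \Delta h + 2 \Rm(h) - \Ric \circ h - h \circ \Ric - \Lie_V h, \\
Q(h) &= \nabla (h * \nabla h) + \nabla h * \nabla h + \Rm * h * h.
\end{align*}
Here $*$ denotes contractions whose coefficients are analytic functions of $h$. Note that $V$ does not enter $Q$, because $\Lie_V g$ is linear in $g$.

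Fix $\ell = N + 4$. On $G$-invariant symmetric $2$-tensors we use the norms
\begin{equation*}
\norm{h}_\cX = \norm{h/\varrho} + \norm{\nabla h}_{H^\ell}, \qquad \norm{P}_\cY = \sup_{\norm{v}_\cH \leq 1} \Big| \int_M \langle P, v \rangle \Big| + \norm{P}_{H^{\ell-1}}.
\end{equation*}
By (\ref{sobolev-ineq}) we have $\norm{h}_{L^{2N/(N-2)}} \leq C \norm{h}_\cX$. The Sobolev embedding on unit balls then shows that
\begin{equation}
\label{embedding}
|\nabla^j h| \leq C \norm{h}_\cX \quad \text{and} \quad |\nabla^j h| \rightarrow 0 \text{ at infinity}, \qquad 0 \leq j \leq \tfrac{\ell+1}{2}.
\end{equation}
In particular $\norm{h}_\cX$ controls $\nabla h$ and $\nabla^2 h$ in every $L^p$ with $2 \leq p \leq \infty$.

The drift term in $L$ does not define a bounded bilinear form on $\cH$. We therefore add a small term of order zero, which we remove at the end.

\begin{lem}
\label{linear}
For $0 < \lambda \leq 1$ and $P \in \cY$ the equation $(L - \lambda) h = P$ has a unique $G$-invariant solution $h \in H^{\ell+1}$. It satisfies $\norm{h}_\cX \leq C \norm{P}_\cY$, where $C$ does not depend on $\lambda$ or $\delta$.
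\end{lem}
\begin{proof}
By (\ref{curvature}) we have $|\Ric| + |\nabla V| \leq C \delta \varrho^{-2}$. Since $\int \langle \nabla_V h, h \rangle = -\frac12 \int (\dv V) |h|^2$, Lemma \ref{coercive} gives for small $\delta$
\begin{equation*}
-\int_M \langle (L - \lambda) h, h \rangle \geq \frac{c}{2} \norm{h}_\cH^2 + \lambda \norm{h}^2.
\end{equation*}
The Lax-Milgram theorem in the $G$-invariant part of $H^1$ yields a unique solution, and $\norm{h}_\cH \leq C \norm{P}_\cY$. By elliptic regularity and bounded geometry, $h \in H^{\ell+1}$.

To bound the higher derivatives uniformly, write the equation as
\begin{equation*}
\Delta h - \lambda h = P + \nabla_V h + S * h,
\end{equation*}
where $|\nabla^j S| \leq C_j \varrho^{-2}$ for all $j$. For $1 \leq j \leq \ell$ apply $\nabla^j$, pair with $\nabla^j h$, and integrate by parts once in the terms containing $\Delta$ and $P$. The term with $\lambda$ has a favorable sign. By (\ref{curvature}), every undifferentiated $h$ on the right comes with a factor $O(\varrho^{-2})$. Hence
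\begin{equation*}
\norm{\nabla^{j+1} h} \leq C \Big( \norm{\nabla^{j-1} P} + \norm{h/\varrho} + \sum_{i=1}^{j} \norm{\nabla^i h} \Big),
\end{equation*}
and the estimate follows by induction on $j$.
\end{proof}

\begin{lem}
\label{quadratic}
If $\norm{h}_\cX$ and $\norm{h'}_\cX$ are small, then
\begin{equation*}
\norm{Q(h) - Q(h')}_\cY \leq C (\norm{h}_\cX + \norm{h'}_\cX) \norm{h - h'}_\cX.
\end{equation*}
\end{lem}
\begin{proof}
We treat the case $h' = 0$. Differences are estimated in the same way, one factor at a time. For a compactly supported test tensor $v$, integration by parts and H\"older's inequality give
\begin{equation*}
\Big| \int \langle Q(h), v \rangle \Big| \leq C \norm{h}_{L^\infty} \norm{h}_\cH \norm{v}_\cH + C \norm{\nabla h}_{L^{4N/(N+2)}}^2 \norm{v}_{L^{2N/(N-2)}}.
\end{equation*}
As $\frac{4N}{N+2} \geq 2$, the right hand side is at most $C \norm{h}_\cX^2 \norm{v}_\cH$ by (\ref{sobolev-ineq}).

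Now let $j \leq \ell - 1$. Each term of $\nabla^j Q(h)$ is at least quadratic in $h$ and contains at most $\ell + 1$ derivatives of $h$ in total. If it contains none, then it carries a factor $O(\varrho^{-2})$. We estimate the factor with the most derivatives, or $h/\varrho$, in $L^2$, and all other factors by (\ref{embedding}).
\end{proof}

\begin{thm}
\label{existence}
For small $\delta$ there is a smooth tensor $h$ with $\norm{h}_\cX \leq C \delta^{3/2}$ such that the complete metric $g = \tilde g + h$ and the vector field $U = V - W$ satisfy
\begin{equation}
\label{nongradient}
2\Ric(g) + \Lie_U g = 0.
\end{equation}
\end{thm}
\begin{proof}
By Lemma \ref{error} we have $\norm{E}_\cY \leq C \delta^{3/2}$. By Lemmas \ref{linear} and \ref{quadratic}, the map
\begin{equation*}
h \mapsto (L - \lambda)^{-1} (2E - Q(h))
\end{equation*}
is a contraction of a ball of radius $C\delta^{3/2}$ in $\cX$, for all $\lambda \in (0,1]$ and all small $\delta$ independent of $\lambda$. Let $h_\lambda$ be its fixed point. By (\ref{embedding}) these tensors are uniformly bounded in $C^4$. So along a sequence $\lambda \rightarrow 0$ they converge in $C^3_{loc}$ to a tensor $h$, which obeys the same bound in $\cX$ and solves $Lh + Q(h) = 2E$. Elliptic regularity shows that $h$ is smooth, and (\ref{deturck}) gives (\ref{nongradient}). The metric $g$ is uniformly equivalent to $\tilde g$ and hence complete.
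\end{proof}

\section{Existence of a potential function}
\label{sec:potential}
We now show that the soliton of Theorem \ref{existence} is gradient.

\begin{lem}
\label{gradient}
For small $\delta$ there is a function $f$ on $M$ with $U = \nabla^g f$.
\end{lem}
\begin{proof}
Let $U^\flat = g(U, \cdot) = dt + h(V, \cdot) - g(W, \cdot)$ and $\alpha = dU^\flat$. The term $dt$ drops out of $\alpha$. So (\ref{curvature}) and $h \in \cX$ imply that $\alpha \in H^2$, and in particular $\alpha \in \cH$.

We first compute with respect to $g$. Applying the contracted Bianchi identity to (\ref{nongradient}) gives $\Delta U^\flat + \Ric(U, \cdot) = 0$. By Bochner's formula and (\ref{nongradient}),
\begin{equation*}
(dd^* + d^*d) U^\flat = 2 \Ric(U, \cdot) = -(\Lie_U g)(U, \cdot) = -\Lie_U U^\flat.
\end{equation*}
Taking the exterior derivative, we get $d d^* \alpha = -\Lie_U \alpha$. We pair this with $\alpha$ and integrate by parts, which is allowed because $U$ is bounded and $g$ is complete. The result is
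\begin{equation*}
\norm{d_g^* \alpha}^2 \leq C \int_M |\nabla^g U| |\alpha|^2.
\end{equation*}
Now $|\nabla^g U| \leq C (\delta \varrho^{-2} + |\nabla h| + |\nabla^2 h|)$, and the last two terms have $L^{N/2}$-norm at most $C \delta^{3/2}$. So H\"older's inequality and (\ref{sobolev-ineq}) give $\norm{d_g^* \alpha}^2 \leq C \delta \norm{\alpha}_\cH^2$. In the same way
\begin{equation*}
\norm{d_g^* \alpha - d_{\tilde g}^* \alpha} \leq C \norm{h}_{L^\infty} \norm{\nabla \alpha} + C \norm{\nabla h}_{L^N} \norm{\alpha}_{L^{2N/(N-2)}} \leq C \delta^{3/2} \norm{\alpha}_\cH.
\end{equation*}
Since $d\alpha = 0$, we have shown that $\cD(\alpha) \leq C \delta \norm{\alpha}_\cH^2$. For small $\delta$, Lemma \ref{coercive} forces $\alpha = 0$. As $M$ is simply connected, $U^\flat$ is exact.
\end{proof}

\section{Asymptotics}
It remains to verify the geometric properties of $(M,g,f)$. We begin with the two that need an argument.

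\begin{lem}
\label{nontrivial}
For small $\delta$ the metric $g$ is not Ricci-flat.
\end{lem}
\begin{proof}
At $t = 0$ we have $\eps = 1$ and $\sigma = -i\delta/\gamma$, so $\dot g_0 = -\frac{\delta}{\gamma} B$ by (\ref{gdot}). Using (\ref{embedding}), Lemma \ref{error} and (\ref{sizes}), we find on this slice
\begin{equation*}
\Ric(g) = -\nabla^2 t + E + O(\delta^{3/2}) = \frac{\delta}{2\gamma} B + O(\delta^{3/2}).
\end{equation*}
By Lemma \ref{H-lemma} the fixed tensor $B$ is non-zero at some point.
\end{proof}

\begin{lem}
\label{cone}
The tangent cone of $(M,g)$ at infinity is $(C \times \R, g_C + dt^2)$.
\end{lem}
\begin{proof}
Let $\lambda(t) \in \C$ solve $\dot\lambda/\lambda = \frac{\gamma}{k} \bar\sigma$ with $\lambda(0) = 1$. Multiplication by $\lambda(t)$ scales $g_C$ by $\eps^2$ and is generated by $a\, r\partial_r - b \xi$. For large $\rho_1$ identify the ends of $X$ and $C$, and define
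\begin{equation*}
\Theta(x,t) = (\lambda(t) \phi_t(x), t) \in C \times \R \quad \text{on} \quad M' = \{\rho(\phi_t(x)) > \rho_1\}.
\end{equation*}
Then $\Theta_* \partial_t - \partial_t$ is the image of $-a(Z - r\partial_r) + b(JZ - \xi)$ under $\lambda(t)$, so its length is at most $C \delta \varrho^{1-\gamma}$. Moreover $\Theta_* g_t = g_C + O(\rho^{-\gamma})$, while $\beta_t$ and $h$ tend to zero as $\varrho \rightarrow \infty$. Hence $\Theta$ distorts lengths by a factor that tends to $1$ as $\rho_1 \rightarrow \infty$.

The complements of $M'$ and of $\Theta(M')$ meet the slice at $t$ in sets of diameter $O(\eps(t))$, and $\eps(t) = o(|t|)$. They therefore shrink to lines when we blow down. Curves in $C \times \R$ can be pushed off the axis $\{r = 0\}$ at an arbitrarily small cost in length. So in the limit, distances in $M$ are at most the corresponding distances in $C \times \R$.

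Conversely, a curve in $M'$ has almost the length of its image under $\Theta$. For a curve that leaves $M'$ we use the map $(\varrho, t): M \rightarrow \R^2$, whose local Lipschitz constant tends to at most $1$ at infinity by (\ref{lipschitz}). It shows that such a curve is, in the limit, no shorter than the shortest path in $C \times \R$ that joins the corresponding points and meets the axis. Blowing down and then letting $\rho_1 \rightarrow \infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fermat-thm}]
By Theorem \ref{existence} and Lemma \ref{gradient}, $(M,g,f)$ is a complete steady gradient Ricci soliton. Statement (1) follows from Lemmas \ref{sobolev} and \ref{cone}.

The curvature tends to zero at infinity by (\ref{curvature}) and (\ref{embedding}). On a steady gradient soliton
\begin{equation*}
\Delta R - \langle \nabla f, \nabla R \rangle = -2 |\Ric|^2.
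\end{equation*}
Since $R \rightarrow 0$ at infinity and $\Ric \not\equiv 0$ by Lemma \ref{nontrivial}, the strong maximum principle gives $R > 0$. Suppose that $M = M_1 \times M_2$ is a non-trivial Riemannian product, with $M_2$ non-compact. The decay of the curvature forces $M_1$ to be flat. Being simply connected, $M_1$ is then non-compact, so $M_2$ is flat as well. This contradiction proves (2).

The function $R + |\nabla f|^2$ is constant, and $|\nabla f|^2 = |V - W|_g^2 = 1 + O(|h| + |\nabla h|)$. Evaluating at infinity shows that the constant is $1$. Hence $R = 1 - |\nabla f|^2 \leq C \delta^{3/2}$. In particular $|\nabla f| \geq \frac12$, so $f$ maps every flow line of $\nabla f$ onto $\R$. This proves (3).

As $\delta \rightarrow 0$ we have $\eps \rightarrow 1$, $\phi_t \rightarrow \mathrm{id}$ and $\beta_t \rightarrow 0$ smoothly on compact sets, and $h \rightarrow 0$ in $C^2$. So $g \rightarrow dt^2 + \hat g$. By (2) there is no parallel vector field, so $g$ determines $\nabla f$. The number $\sup R / (R + |\nabla f|^2)$ is therefore an invariant of the homothety class of $g$. It is positive and tends to zero with $\delta$, which proves (4).
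\end{proof}

\section{Conjectures}
\label{sec:conj}
We close with two problems that the construction leaves open. The inequalities (\ref{admissible}) were needed only so that the single correction $\beta_t$ leaves an error of finite energy. The formal picture of Section 1.3 requires only $2 < \gamma < n - 1$. For the quadrics, $k = 2$, this holds as soon as $n \geq 4$, and $X$ is then $T^*S^n$ with Stenzel's metric.

\begin{conj}
For every $n \geq 4$ there is a steady gradient Ricci soliton on $T^*S^n \times \R$ that has Euclidean volume growth and is not Ricci-flat.
\end{conj}

The solitons of Theorem \ref{fermat-thm} satisfy the restriction that Perelman's no local collapsing theorem imposes on singularity models. We do not know whether they actually occur as such.

\begin{conj}
In sufficiently high dimensions there is a Ricci flow on a closed manifold with a singularity model that is a steady soliton, has Euclidean volume growth, and is not Ricci-flat.
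\end{conj}

\section*{Appendix A}
Here we prove Theorem \ref{CY}. We use the following result \cite[Theorem 2.1]{CH13}. Let $(X,\omega)$ be an asymptotically conical K\"ahler manifold of complex dimension $n \geq 2$, and let $e = O(r^p)$ with $-2n < p < -2$. Then there is a unique function $v = O(r^{p+2})$ such that $\omega + i\partial\bar\partial v$ is a K\"ahler form and $(\omega + i\partial\bar\partial v)^n = \exp(e)\, \omega^n$.

On $C \setminus \{0\}$ let $\nu = \overline{\nabla F}/|\nabla F|^2$, where $\nabla F = (\partial F/\partial z_j)_j$. Then $dF(\nu) = 1$ and $\nu(\lambda z) = \lambda^{1-k} \nu(z)$. If $|w|/|z|^k$ is small, the implicit function theorem gives a solution $\tau(z,w) = w + O(w^2)$ of $F(z + \tau \nu(z)) = w$. The maps $\Phi_w(z) = z + \tau \nu(z)$ commute with $G$ and satisfy
\begin{equation}
\label{equivariance}
\Phi_{\lambda^k w}(\lambda z) = \lambda \Phi_w(z), \qquad \lambda \in \C^*.
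\end{equation}
Outside a compact set, $X$ lies in a conical tubular neighborhood of $C$. So $\Phi_1$ identifies the ends of $C$ and $X$.

Expand $\Phi_w^* J$ and the function $\Phi_w^*(\Omega \wedge \bar\Omega)/(\Omega \wedge \bar\Omega)$ to first order in $w$ and $\bar w$ near $\{|z| = 1\}$. By (\ref{equivariance}) the coefficient of $w$ is homogeneous of order $-\gamma$, and $\Lie_\xi$ multiplies it by $-i\gamma$. After rescaling, the remainder at $w = 1$ is $O(r^{-2\gamma})$. So both quantities have expansions of order $0$, with leading terms $J_C$ and $1$.

Let $c_1$ be the constant for which $(\frac{i}{2}\partial\bar\partial r^2)^n = c_1 \Omega \wedge \bar\Omega$ on $C$. With the complex structure of $X$ we then have
\begin{equation*}
\log \frac{(\frac{i}{2} \partial\bar\partial r^2)^n}{c_1 \Omega \wedge \bar\Omega} = e_1 + O(r^{-2\gamma}),
\end{equation*}
where $e_1$ is $G$-invariant and homogeneous of order $-\gamma$, and $\Lie_\xi^2 e_1 = -\gamma^2 e_1$. On functions that are homogeneous of order $2 - \gamma$, the operator $r^2 \Delta_C$ acts as the Laplacian of the link plus $(2 - \gamma)(2n - \gamma)$. This constant is negative, so the operator is invertible. It commutes with $G$ and $\Lie_\xi$. Hence there is a $G$-invariant function $u_1$, homogeneous of order $2 - \gamma$, with $\frac12 \Delta_C u_1 = -e_1$ and $\Lie_\xi^2 u_1 = -\gamma^2 u_1$. Far out on the end, $\tilde u = r^2/2 + u_1$ is strictly plurisubharmonic and
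\begin{equation*}
\log \frac{(i \partial\bar\partial \tilde u)^n}{c_1 \Omega \wedge \bar\Omega} = O(r^{-2\gamma}).
\end{equation*}

Compose $\tilde u$ with a convex non-decreasing function that is constant up to a large value and is eventually the identity. The result extends to a plurisubharmonic function on $X$, which is strictly plurisubharmonic outside a compact set. Add to it a small multiple of $\psi |z|^2$, where $\psi$ is a $G$-invariant compactly supported function that equals $1$ near this compact set. We obtain a $G$-invariant strictly plurisubharmonic function $u_0$ that equals $\tilde u$ near infinity.

Since $2 < 2\gamma < 2n$, the result quoted above gives $v = O(r^{2-2\gamma})$ with
\begin{equation*}
(i\partial\bar\partial (u_0 + v))^n = c_1 \Omega \wedge \bar\Omega.
\end{equation*}
By uniqueness $v$ is $G$-invariant. Put $u = u_0 + v$. The metric $\hat g$ with K\"ahler form $i \partial\bar\partial u$ is complete and Ricci-flat, and $\Omega$ has constant length and is therefore parallel. The function $u = r^2/2 + u_1 + O(r^{2-2\gamma})$ has an expansion of order $2$. As $\hat g$ is built from $J$ and $u$, it has an expansion of order $0$. This proves Theorem \ref{CY}.

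\end{document}
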